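# Tight Bounds for Write-Optimized Predecessor Search and DecreaseKey

Claude

*Autonomous unpublished manuscript*

## Abstract

Hashing beats buffer trees for membership queries in external memory. Iacono and Pătraşcu raised the question of whether predecessor search and range reporting can also be improved. We answer it for sets under insertions.

By extending the routing filter of Conway, Farach-Colton and Shilane from hashed keys to ordered keys, we support insertions in $O(\log N/(B\log\log N))$ I/Os and predecessor queries in $O(\log N/\log\log N)$ I/Os. We also prove a matching cell-probe lower bound. Together with known bounds, this determines the tradeoff between insertion cost $\lambda/B$ and query cost $q$:

$$\min(\lambda,q)\cdot\log\max(\lambda,q)=\Theta(\log N).$$

For range reporting with polynomially large blocks, we show that the same improvement is impossible.

Our lower-bound method also shows that priority queues with DecreaseKey need $\Omega(\log N/(B\log\log N))$ I/Os per operation whenever $B\ge\log^4N$. This closes the gap left by Eenberg, Larsen and Yu and by Jiang and Larsen.

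## 1. Introduction

### Model

Let $L=\log N$, with logarithms in base 2. A word has $w=\Theta(L)$ bits, and a key is one word. The disk consists of blocks of $B$ words with $O(w)$-bit addresses, and internal memory holds $M$ words. An I/O reads a block and may overwrite it.

A structure has *update cost* $\lambda/B$ if every fixed sequence of $n$ updates, starting from the empty structure, takes at most $\lambda n/B$ expected I/Os. It has *query cost* $q$ if every fixed query after such a sequence takes at most $q$ expected I/Os. At most $N$ keys are stored. Throughout, $\lambda,q\ge1$, $N$ is sufficiently large, and $\varepsilon\in(0,1)$ is a constant.

Our lower bounds hold in the cell-probe model. Computation and a read-only random string are free, disk space is unrestricted, and keys may be encoded arbitrarily.

### Previous results

**Upper bounds.** To our knowledge, the best bounds for write-optimized predecessor search are those of buffer trees and $B^\epsilon$-trees [1, 3]. With fan-out $\phi$ they give

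$$\lambda=O(\phi L/\log\phi),\quad q=O(L/\log\phi)\qquad(2\le\phi\le B),\tag{1}$$

$$\lambda=O(L/\log\phi),\quad q=O(\phi L/\log\phi)\qquad(2\le\phi\le M/B).\tag{2}$$

Reducing either parameter to $O(L/\log L)$ raises the other to $L^{1+\Omega(1)}$.

For membership, Iacono and Pătraşcu [6] achieve $q=O(L/\log\lambda)$ for $\lambda\ge\max(\log L,\log_MN)$. Conway, Farach-Colton and Shilane [4] give simpler structures based on routing filters. Both approaches hash the keys and so lose their order. The introduction of [6] raises the possibility of improving predecessor search and range reporting, and [4] explicitly excludes predecessor queries.

**Lower bounds.** Improving on Verbin and Zhang [11], Iacono and Pătraşcu prove the cell-probe bound

$$q=\Omega(L/\log\lambda)\tag{3}$$

for membership, when $B\ge L$, $M\le N^{1-\varepsilon}$ and $2\le\lambda\le(1-\varepsilon)B$. This says nothing once $q\ge L$. In particular, it allows predecessor search with $\lambda=O(1)$ and $q=O(L)$.

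Other bounds hold in restricted models. Brodal and Fagerberg [3] treat comparison-based structures, and Wang, Lu and Chen [12] treat a merge-based model. For range reporting with indivisible keys, Yi [14] proves $q\log(\lambda/q)=\Omega(\log B)$ for $q=O(\log B)$, and $\lambda\log q=\Omega(\log B)$ for larger $q$.

**Priority queues.** For priority queues with DecreaseKey, Eenberg, Larsen and Yu [5] prove a lower bound of $\Omega(\log B/(B\log L))$ per operation when $N\ge M^{4+\varepsilon}$. Jiang and Larsen [7] achieve $O(\log(N/B)/(B\log L))$ when $M>BL^{0.01}$, and pose the problem of closing the gap. For polylogarithmic $B$, the earlier lower bound is only $\Omega(1/B)$.

### New results

The predecessor of $a$ is the largest stored key that is at most $a$.

**Theorem 1.** Suppose $B\ge L$ and $BL^{\varepsilon}\le M\le N$. There is a Las Vegas structure using $O(N/B)$ blocks with insertion cost $O(L/(B\log L))$ and predecessor query cost $O(L/\log L)$.

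**Theorem 2.** Suppose $B\ge L^4$, $M\le N^{1-\varepsilon}$ and $w\ge3L$. Any structure that supports insertions and range-emptiness queries, with error probability at most $1/(qL)$ per query, satisfies

$$\lambda=\Omega\big(L/\log(qL)\big).$$

One predecessor query decides range emptiness, so Theorem 2 applies to predecessor search.

**Corollary 3.** Suppose $B\ge L^4$, $B^{1+\varepsilon}\le M\le N^{1-\varepsilon}$ and $w\ge3L$. For Las Vegas predecessor search under insertions:

1. With insertion cost $O(\lambda/B)$, where $L/\log L\le\lambda=o(B)$, the optimal query cost is $\Theta(L/\log\lambda)$.
2. With query cost $O(q)$, where $L/\log L\le q\le M/B$, the optimal insertion cost is $\Theta(L/(B\log q))$.

*Proof.* The lower bounds are (3) and Theorem 2. If the given parameter is at most $L^2$, Theorem 1 gives the upper bound. Otherwise use (1) with $\phi=\lambda/L$, or (2) with $\phi=q/L$. ∎

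For example, take $M=N^{\Theta(1)}$ and logarithmic query cost. Membership is then possible with $\lambda=O(\log\log N)$, whereas predecessor search requires $\lambda=\Theta(\log N/\log\log N)$.

**Theorem 4.** Suppose $B\ge L^4$ and $M\le N^{1-\varepsilon}$. Any Las Vegas priority queue on keys from $[N]$ that supports Insert, ExtractMin and DecreaseKey needs $\Omega(L/(B\log L))$ expected amortized I/Os per operation.

Thus the Jiang–Larsen queue is optimal wherever both its hypotheses and ours hold.

**Theorem 5.** Suppose $B\ge N^\varepsilon$, $M\le N^{1-\varepsilon}$ and $w\ge3L$. If a Las Vegas structure has insertion cost $\lambda/B$ and reports the $K$ keys of a range in $q+O(K/B)$ expected I/Os, then

$$q=\Omega\big(L/\log(2+\lambda/L)\big).$$

Hence (1) is optimal for range reporting even without the indivisibility assumption.

Theorem 1 does not support deletions, and we leave open whether it can be extended to them. The lower bounds apply whether or not deletions are supported.

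### Techniques

The key idea of [4] is to leave keys unmerged, in order of arrival, and to rewrite only a small *routing filter* that tells a query where to look. The filter holds a few characters per key instead of a full word.

We apply this idea to every prefix of every key. A filter cannot order two runs that share a prefix, so we store explicit order information for shared prefixes. This is affordable because each shared prefix reduces the total size of the tries. A query then needs only three runs per buffer. Compact summaries were also used to obtain polylogarithmic fan-out in [7], and storing extreme keys at trie nodes goes back to [13].

The character queues of [4] work because it is known in advance which character of a key will be needed at which time scale. Our hard distribution makes both choices random. Its analysis uses the information-transfer tree [9], two-phase protocols [5], a conditioning argument from [2], and an averaging step in the style of round elimination [8]. Unlike in [5], the two players' inputs are correlated.

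## 2. The data structure

Let $f=\lfloor L^{\min(\varepsilon/2,\,1/8)}\rfloor$ and $F=8f$. Then $F^2\le B$, and $O(FB)$ words fit in memory.

After padding, view each key as a string of $F-1$ characters of $O(w/F)$ bits each. Lexicographic order agrees with integer order. Each key has $F$ prefixes, counting the empty prefix and the key itself. Let $P(S)$ be the set of prefixes of keys in $S$.

### 2.1 Buffers

A *run* is a nonempty sorted list of at most $B$ distinct keys, stored in one block. A *buffer* is a sequence of runs $R_1,R_2,\dots$ in order of arrival.

Let $\operatorname{first}(u)$ be the least $i$ with $u\in P(R_i)$. A pair $(u,i)$ is a *repeat* if $u\in P(R_i)$ and $i>\operatorname{first}(u)$. The buffer is *full* if it has at least $F$ runs or more than $B$ repeats.

Choose one universal hash function $g$ on prefixes, with range size $\Theta(BF^5)$ and collision probability at most $1/(BF^5)$. Each buffer has a header with two parts.

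* **The routing filter** is an array $T$. Entry $T[y]$ is the least $i$ such that $g(u)=y$ for some $u\in P(R_i)$. It is 0 if there is no such $i$.
* **The records** number at most $B$ and include one for every repeat. The record of a pair $(u,i)$ with $u\in P(R_i)$ contains $u$, $i$, the smallest and largest keys of $R_i$ with prefix $u$, and all characters $z$ with $uz\in P(R_i)$.

The filter takes $O(BF^5\log F)=O(Bw)$ bits. In the trie of a run, the sum of (number of children $-1$) over internal nodes is less than $B$. The records therefore contain at most $B+FB$ characters in total. So the header occupies $O(1)$ blocks.

A buffer of at most $F$ runs has at most $BF^2$ prefixes. Consequently, for any fixed string $u$,

$$\Pr[u\text{ collides with a different prefix in the buffer}]\le F^{-3}.\tag{4}$$

This uses the fact that the buffer's contents are independent of $g$, which we verify in Section 2.3.

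**Appending a run.** To append $R_i$ to a non-full buffer, read the header. Create a record for each $u\in P(R_i)$ with $T[g(u)]\ne0$, and then update $T$. Every new repeat receives a record.

If there are now more than $B$ records, perform an *audit*: read all runs and discard the records that are not repeats. If more than $B$ remain, the buffer is full. Thus fullness is detected exactly.

An append costs $O(1)$ I/Os, plus $O(F)$ if there is an audit. By (4), the expected number of records that are not repeats is at most $B/F$. If the buffer has at most $B/2$ repeats after an append, Markov's inequality bounds the audit probability by $2/F$. Such an append has expected cost $O(1)$.

### 2.2 Searching a buffer

To *fetch* a string $u$ means to read run $\operatorname{first}(u)$, or to determine that $u$ is absent. If $T[g(u)]=0$, then $u$ is absent. Otherwise read run $T[g(u)]$. If that run contains the prefix $u$, it is the first to do so. If it does not, a collision has occurred, and we read all the runs.

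**Lemma 6.** The predecessor of a key $a$ within a non-full buffer can be found in $O(1)$ expected I/Os.

*Proof.* Call a key *listed* if it is the smallest or largest key of some record. Let $p_0$ be the largest listed key that is at most $a$. If $p_0=a$, return it. Otherwise let $m$ be the length of the longest common prefix of $p_0$ and $a$, with $m=-1$ if $p_0$ does not exist. Fetch the following strings:

1. $u'=a[1..m+1]$;
2. $u=a[1..m]$, if $m\ge0$;
3. $uz$, if $m\ge0$, where $z$ is the largest character smaller than $a[m+1]$ in any record for $u$, if there is one.

Return the largest key that is at most $a$ among $p_0$ and the fetched runs.

For correctness, let $p\in R_i$ be the true predecessor and suppose $p\ne p_0$. Then $p$ is not listed, and it shares at least $m$ characters with $a$.

*Case 1: $p$ has prefix $u'$.* Suppose $(u',i)$ is a repeat. The smallest key of $R_i$ with prefix $u'$ is then listed and is at most $a$. So $p_0$ exists and lies between this key and $a$, which forces $p_0$ to have prefix $u'$. This contradicts the definition of $m$. Hence $i=\operatorname{first}(u')$, and $R_i$ is fetched.

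*Case 2: $p$ shares exactly $m$ characters with $a$.* If $i=\operatorname{first}(u)$, then $R_i$ is fetched. Otherwise the record of $(u,i)$ contains the character $p[m+1]<a[m+1]$, so $z$ exists and $z\ge p[m+1]$.

Some key in the buffer has prefix $uz$, and all such keys are smaller than $a$. By maximality of $p$, we have $z=p[m+1]$, and $p$ is the largest key of $R_i$ with prefix $uz$. Since $p$ is not listed, $(uz,i)$ is not a repeat. Hence $i=\operatorname{first}(uz)$, and $R_i$ is fetched.

For the cost, note that the fetched strings may depend on $g$. However, each is either a prefix of $a$ or is determined by a prefix of $a$ and a run. They therefore belong to a set of at most $2F^2$ strings that is independent of $g$. By (4), we read all the runs with probability at most $2/F$. ∎

### 2.3 The tree

Use a search tree with all leaves at the same depth. Internal nodes have between $f$ and $2f$ children, except that the root may have as few as two. Each internal node has a buffer. Leaves hold between $\lfloor B/2\rfloor$ and $B$ keys, except when there is only one leaf. The height is at most some $H=\Theta(L/\log L)$.

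Each node is responsible for an interval of keys. For every leaf but the first, the left endpoint of its interval is a key stored in that leaf.

Insertions are collected in memory. Every $B$ insertions form a run, which is *delivered* to the root. In general, a delivery is a sorted list cut into runs, all but the last of size $B$. It is handled as follows.

* **At a leaf,** merge the list into the leaf and split the leaf as needed.
* **At an internal node,** append the runs one at a time. If the buffer becomes full, *flush* it. To flush, load its runs, merge them with the rest of the list, and empty the buffer. Then partition the result among the children and deliver each nonempty part. Afterwards, split the node if it has more than $2f$ children.

Merges remove duplicates, and lists are written to disk before recursive calls. When the root splits, we add levels above it. An internal node splits only after a flush, when its buffer is empty. Splitting costs $O(1)$ I/Os per node created.

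Fullness is defined without reference to $g$. So the tree and all its runs are independent of $g$.

**Queries.** By the endpoint invariant, the predecessor of $a$, if it exists, lies in the interval of $a$'s leaf. It is therefore in that leaf, in a buffer on the path to it, or in memory. Lemma 6 gives expected cost $O(H)$.

**Insertions.** Over $n$ insertions, let $A$ be the number of runs created, $\Phi$ the number of flushes, and $\rho$ the number of repeats created. For this count, regard all runs of a delivery as appended before any flush.

Each inserted key takes part in at most $H$ flushes. A flush of $k$ keys creates at most $k/B+2f$ runs. Each flush consumes at least $F$ runs or more than $B$ repeats. Hence

$$A\le(H+1)n/B+2f\Phi,\qquad \Phi\le A/F+\rho/B.\tag{5}$$

To bound $\rho$, consider the potential $\sum_S|P(S)|$, where $S$ ranges over the key sets of all buffers and of all runs awaiting delivery.

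* A new key adds at most $F$.
* Appending a run subtracts exactly the number of new repeats.
* A flush cuts a sorted set into consecutive runs. A prefix that occurs in one of these runs and also in an earlier one is a prefix of the later run's first key. So the flush adds at most $F$ per run created.
* Delivery to a leaf does not increase the potential.

The potential starts at zero and stays nonnegative, so $\rho\le F(n+A)$.

Since $F^2\le B$, (5) now gives $\Phi\le2A/F+Fn/B$. Using $2f=F/4$, we get

$$A\le(H+1)n/B+A/2+F^2n/(4B).$$

Thus $A=O(Hn/B)=O(n)$ and $\rho=O(Fn)$.

Apart from audits of buffers with more than $B/2$ repeats, the expected cost is $O(A+n/B)$. Call the period between two emptyings of a buffer a *lifetime*. At most $2\rho/B$ lifetimes reach more than $B/2$ repeats. Each has at most $F$ audits, costing $O(F)$ each. These audits cost $O(F^3n/B)=O(Hn/B)$ in total.

Finally, there are $O(1+N/(Bf))$ buffers of $O(F)$ blocks each, so the space is $O(N/B)$ blocks. This proves Theorem 1. ∎

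## 3. A communication lemma

Fix a string length $k$, a nonempty set of lengths $\Lambda\subseteq[k]$, integers $n$ and $D$, and a probability $0<p\le1/2$. A *template* is generated by choosing a uniform length in $\Lambda$ and then a uniform bit string of that length.

Generate the following independently for each slot $s\in[n]$.

* Let $Y_s=(Y_{s,1},\dots,Y_{s,D})$ consist of independent templates.
* Independently, let $J_s\in[D]$ be uniform, and let the bit $\theta_s$ be 1 with probability $p$.
* If $\theta_s=0$, let $X_s\in\{0,1\}^k$ be uniform. If $\theta_s=1$, let $X_s$ be a uniform $k$-bit extension of $Y_{s,J_s}$.

Alice holds $X=(X_s)$ and Bob holds $Y=(Y_s)$. They run a protocol with independent public coins $Z$ and no private coins. Its transcript $\Pi=(\Pi_1,\Pi_2)$ has two phases, and the first ends with an explicit signal. Let $a_i$ and $b_i$ be the expected numbers of bits sent by Alice and Bob in phase $i$. Put

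$$\alpha=\frac{a_1+a_2}{n},\qquad \eta=\max\left\{\frac{a_1}{n},\ \frac{b_2}{n},\ \frac{a_1+b_1+kn}{Dn}\right\}.$$

Choose an independent uniform slot $s$. Write $x,y,\theta,J$ for its variables, and let $\ell=|y_J|$. Note that $x$, $\theta$ and $\ell$ are mutually independent. Define

$$W=(Z,s,X_{<s},Y_{>s}),\qquad \Gamma=(\Pi,W),\qquad V=(\Gamma,Y,\theta,J).$$

The lemma says that when $\eta$ is small, what Alice reveals about $x$ hardly depends on whether $x$ extends a template, or on where that template ends.

**Lemma 7.** There is a distribution $\nu_\Gamma$ on $\{0,1\}^k$, determined by $\Gamma$, with the following properties.

**(a)** Given $V$, the string $x$ has law $\nu_\Gamma$ if $\theta=0$. If $\theta=1$, it has law $\nu_\Gamma$ conditioned on extending $y_J$.

**(b)** $\mathbb E[\log(2^k\nu_\Gamma(x))\mid\theta=0]\le2\alpha$.

**(c)** For any events $(G_i)_{i\in\Lambda}$ determined by $(\Gamma,x)$,

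$$\Big|\Pr[G_\ell\mid\theta=1]-\frac1{|\Lambda|}\sum_{i\in\Lambda}\Pr[G_i\mid\theta=0]\Big|=O(\sqrt\eta/p).$$

*Proof.* We write $I$ for mutual information. We repeatedly use that, given $(x,y)$, the pair $(\theta,J)$ is independent of the other inputs and the coins.

**(a)** For fixed $Z$, the inputs that produce a transcript $\pi$ form a rectangle $\mathcal A_\pi\times\mathcal B_\pi$. Given $(W,Y,\theta,J)$, the suffix $X_{>s}$ is independent of $x$, and its law is determined by $W$. So the likelihood of $\pi$, as a function of the value $\xi$ of $x$, is proportional to

$$\Pr[(X_{<s},\xi,X_{>s})\in\mathcal A_\pi\mid W].$$

Normalize this function to obtain $\nu_\Gamma$. Bayes' rule gives (a).

**(b)** By the chain rule,

$$I(\Pi;x,\theta,J\mid W,Y)=I(\Pi;x\mid W,Y)=\tfrac1nI(\Pi;X\mid Y,Z)\le\alpha.\tag{6}$$

The inequality holds because, given $(Y,Z)$, Alice's bits are a prefix-free encoding of $\Pi$. Hence $I(\Pi;x\mid W,Y,\theta,J)\le\alpha$. By (a), the case $\theta=0$ contributes $1-p$ times the expectation in (b). The case $\theta=1$ contributes a nonnegative amount. This proves (b).

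**(c)** Let $\Gamma_1=(\Pi_1,W)$. All distances below are total variation distances.

*Step 1.* The variable $W$ is independent of $(x,y,\theta,J)$, and $Y_{<s}$ is independent of $x$ given $(y,W)$. As in (6),

$$I(\Gamma_1;x,\theta,J\mid y)=I(\Pi_1;x\mid y,W)\le I(\Pi_1;x\mid Y,W)\le a_1/n\le\eta.$$

Consider the modified law in which $\Gamma_1$ is drawn from its conditional law given $y$ alone. By Pinsker's inequality, it is within $\sqrt\eta$ of the true law.

*Step 2.* We have

$$I(\Gamma_1;y)\le\frac1n\sum_{t=1}^n I(\Pi_1,X;Y_t\mid Y_{>t},Z)\le\frac{a_1+b_1+kn}{n}\le\eta D.$$

The templates are independent, so $\sum_d I(\Gamma_1;y_d)\le\eta D$. Under the modified law, $J$ is independent of $(\Gamma_1,y)$, which gives $I(\Gamma_1;J,y_J)\le\eta$. Also, $(x,\theta,\ell)$ is generated from $y_J$ using fresh randomness. Thus $I(\Gamma_1;x,\theta,\ell)\le\eta$ under the modified law.

Apply Pinsker's inequality again and combine with Step 1. The true law of $(\Gamma_1,x,\theta,\ell)$ is within $2\sqrt\eta$ of the product of its four marginals.

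*Step 3.* Given $(W,x)$, the variables $X_{>s}$ and $Y_{\le s}$ are independent. Conditioning on the rectangle of $\Pi_1$ preserves this independence. Therefore

$$
\begin{aligned}
I(\Pi_2;\theta,\ell\mid\Gamma_1,x)&\le I(\Pi_2;y\mid\Gamma_1,x)\le I(\Pi_2;y\mid\Gamma_1,X)\\
&=\tfrac1nI(\Pi_2;Y\mid\Pi_1,X,Z)\le b_2/n\le\eta.
\end{aligned}
$$

So, at a further distance $\sqrt\eta$, we may draw $\Pi_2$ from its conditional law given $(\Gamma_1,x)$ alone.

Altogether, the law of $(\Gamma,x,\theta,\ell)$ is within $3\sqrt\eta$ of a law in which $(\Gamma,x)$, $\theta$ and $\ell$ are independent, and $\theta$ and $\ell$ have their true marginals. Under that law, the difference in (c) is zero. Conditioning on a value of $\theta$ multiplies errors by at most $1/p$. ∎

## 4. From data structures to protocols

This section is common to Theorems 2 and 4. For Theorem 4, set $q=1$. We may round $N$ down to a power of two. Let $R$ be the power of two in $[qL,2qL)$, and define

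$$\Delta=R^8,\qquad h=\left\lfloor\frac{\varepsilon L}{4\log\Delta}\right\rfloor,\qquad n_j=2^{\lceil(1-\varepsilon/2)L\rceil}\Delta^j\quad(0\le j\le h).$$

Then $h=O(L/\log L)$, $n_h\le2N^{1-\varepsilon/4}$ and $Mw/n_0=N^{-\Omega(1)}$.

Since $\lambda\ge1$, both theorems follow once we refute

$$\lambda\le\kappa h\tag{7}$$

for a sufficiently small constant $\kappa\in(0,1)$. Assume (7), which implies $h\ge1$. The hidden constants below do not depend on $\kappa$.

### The distribution

There are $N$ time steps. A *level-$j$ interval* is an aligned block of $n_j$ steps. For $j\ge1$, it has $\Delta$ children and owns a table of independent templates with $n_{j-1}$ rows and $D$ columns. Each application will specify $D\ge L^4$, $k=O(L)$ and $\Lambda$.

Each step $t$ independently chooses a uniform column and a *role*. The role is 0 with probability $1/2$, and is each of $1,\dots,h$ with probability $1/(2h)$. The step then generates a $k$-bit string $x_t$.

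* With role 0, the string is uniform.
* With role $j\ge1$, take the table of the level-$j$ interval containing $t$. The string is a uniform extension of the template in row $t\bmod n_{j-1}$ and the chosen column.

Each application turns this data into $O(N)$ operations. Operations at step $t$ depend on $x_t$. Operations at the start or end of an interval depend on its table and on the answers they receive. These belong to the interval but to none of its children.

### Choosing an interval

For an interval $C$ with parent $v$, let $\operatorname{in}(C)$ count the I/Os made during $C$. Let $\operatorname{out}(C)$ count the I/Os made in $v$, after $C$, to a block whose previous access was in $C$.

Each I/O is counted by at most one $\operatorname{out}(C)$, because $v$ must be the smallest interval containing both accesses. So there is a level $j\in[h]$ such that, for $n=n_{j-1}$ and a uniformly random level-$(j-1)$ interval $C$,

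$$\mathbb E\operatorname{in}(C)=O(\lambda n/B),\qquad \mathbb E\operatorname{out}(C)=O(\lambda n/(Bh)).$$

Fix this $j$, and let $v$ be the parent of the random interval $C$.

### The players' inputs

Bob's input $Y$ is the table of $v$. Identify the slots with the steps of $C$. Call a slot *active* if its role is 0 or $j$.

For an active slot $s$, let $X_s$ be its string, $J_s$ its column, and $\theta_s$ the indicator of role $j$. This gives the distribution of Section 3 with $p=1/(h+1)$. For an inactive slot, draw unused dummy variables $(X_s,J_s,\theta_s)$ from that same distribution, given $Y_s$.

The public coins $Z$ consist of:

* $C$, the structure's coins, and all tables other than that of $v$;
* the set of active slots;
* the roles, columns and random extension bits of all steps other than the active slots.

The coins $Z$ are independent of the slot variables. The strings inside $C$ are determined by $(Z,X)$, and those outside $C$ by $(Z,Y)$.

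### The protocol

*Phase 1.* Bob simulates the structure up to the start of $C$ and sends its internal memory. Alice simulates $C$. On her first access to each block, she sends its address and Bob returns its contents. She then signals the end of the phase.

*Phase 2.* Alice sends the internal memory. Bob continues the simulation to the end of $v$. Whenever he needs a block last accessed in $C$, he sends its address and Alice returns its contents. He knows which blocks these are from phase 1.

At the end, Bob knows the internal memory, the addresses of the blocks last accessed in $C$, and the contents of every other block. The costs are

$$a_1,b_2=O(\lambda nw/B+1),\qquad b_1=O(\lambda nw+Mw),\qquad a_2=O(\lambda nw/h+Mw).$$

By (7) and $B,D\ge L^4$, we have $\eta=O(h/L^3)$. Hence

$$\sqrt\eta/p=O\big((h/L)^{3/2}\big)=o(1),\qquad \alpha=O(\kappa L)+o(1).\tag{8}$$

Let $\mathcal E$ be the event that the random slot $s$ is active and $\theta=1$, that is, that it has role $j$. This event is determined by $V$ and is independent of the structure's coins. Moreover, $\Pr[\mathcal E\mid\theta=1]\ge1/2$.

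## 5. Proof of Theorem 2

Use characters of $\sigma=16\log R$ bits, so that $2^\sigma=\Delta^2$. Let $m=\lfloor L/\sigma\rfloor$. Since $h\ge1$, we have $m\ge L/(2\sigma)$. Set

$$D=L^4,\qquad k=L+m\sigma,\qquad\Lambda=\{L+i\sigma:0\le i<m\}.$$

Step $t$ inserts the key consisting of $x_t$, then $t$ in binary, then padding. These keys are distinct and fit in $w\ge3L$ bits. Asking whether some key has a given prefix is a range-emptiness query.

Consider the state at the end of $v$. For each character $z$, consider running the query for the prefix $y_Jz$ from this state. Let $S$ be the set of $z$ for which the query either accesses a block last accessed in $C$ or answers "nonempty".

Bob can simulate each query up to its first such access. Thus $S$ is determined by $V$.

Let $z^*$ be the character of $x$ that follows its first $\ell$ bits. On $\mathcal E$, the string $y_Jz^*$ is a prefix of an inserted key. The error probability is at most $2/R$, so

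$$\Pr[z^*\in S\mid\mathcal E]\ge1-2/R.\tag{9}$$

We show that $S$ is small and that $z^*$ is too unpredictable for (9) to hold.

**The set $S$ is small.** Let $z$ be an independent uniform character. If $z\in S$, then one of three things happens.

*(i) The query accesses a block last accessed in $C$.* First use an independent uniform column $d$ in place of $J$. Given $v$, the query for $y_dz$ and its execution do not depend on which child of $v$ is $C$. So it accesses such a block with probability at most $q/\Delta$.

Now condition on slot $s$ having role $j$ and column $d$. This event has probability $1/(2hD)$, and conditioning on it gives exactly the experiment conditioned on $\mathcal E$. So case (i) has conditional probability at most $2hDq/\Delta=O(1/R)$.

*(ii) Some inserted key has prefix $y_Jz$.* Only $\Delta$ steps can use row $s$ of the table of $v$. Every other step's string is uniform and independent of $y_J$, so it extends $y_J$ with probability at most $1/N$. In expectation, at most $\Delta+1$ keys extend $y_J$. So case (ii) has conditional probability at most $(\Delta+1)/\Delta^2$.

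*(iii) The query errs.* This has conditional probability at most $2/R$.

Adding the three cases gives

$$\mathbb E\big[|S|/2^\sigma\mid\mathcal E\big]=O(1/R).\tag{10}$$

**The character $z^*$ is unpredictable.** For $i\in\Lambda$, define

$$r_i=2^\sigma\,\nu_\Gamma\big(x[i+1..i+\sigma]\ \big|\ x[1..i]\big),\qquad G_i=\{r_i>\sqrt R\},$$

where indices refer to bits. Then

$$2^k\nu_\Gamma(x)=2^L\nu_\Gamma(x[1..L])\prod_{i\in\Lambda}r_i.$$

Condition on $\theta=0$. By Lemma 7(a), the expected logarithm of $2^L\nu_\Gamma(x[1..L])$ is an average of relative entropies, so it is nonnegative. Lemma 7(b) then gives

$$\sum_{i\in\Lambda}\mathbb E[\log r_i\mid\theta=0]\le2\alpha.$$

The negative part of each $\log r_i$ has conditional expectation at most $\max_{0<r\le1}r\log(1/r)<1$. By Markov's inequality and (8),

$$\frac1m\sum_{i\in\Lambda}\Pr[G_i\mid\theta=0]\le\frac{2\alpha/m+1}{\frac12\log R}=O(\kappa)+o(1).$$

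Lemma 7(c) transfers this bound to $\Pr[G_\ell\mid\theta=1]$. Conditioning further on $\mathcal E$ loses at most a factor of two, so

$$\Pr[G_\ell\mid\mathcal E]=O(\kappa)+o(1).\tag{11}$$

Given $V$ and $\theta=1$, the character $z^*$ has law $\nu_\Gamma(\cdot\mid y_J)$, by Lemma 7(a). When $G_\ell$ fails, $z^*$ takes a value whose probability is at most $\sqrt R/2^\sigma$. Since $S$ and $\mathcal E$ are determined by $V$, (10) yields

$$\Pr[z^*\in S\text{ and not }G_\ell\mid\mathcal E]\le\sqrt R\cdot O(1/R)=o(1).$$

Together with (11), this gives $\Pr[z^*\in S\mid\mathcal E]=O(\kappa)+o(1)$. For small $\kappa$, this contradicts (9). ∎

## 6. Proof of Theorem 4

Set $k=L$, $\Lambda=\{L\}$ and $D=\lceil\Delta/h\rceil\ge L^4$. Templates are now whole keys from a universe of size $N$.

Priorities are pairs (level, key), ordered lexicographically, with levels in $\{0,\dots,h+1\}$. Begin by inserting all $N$ keys at level $h+1$. Then proceed as follows.

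* **At the start of a level-$i$ interval,** for $i\ge1$, decrease each distinct key in its table to level $i$.
* **At step $t$,** decrease $x_t$ to level 0, extract it, and reinsert it at level $h+1$.
* **At the end of a level-$i$ interval,** for $i\ge1$, repeatedly extract the minimum and reinsert it at level $h+1$. Stop when the extracted entry has level greater than $i$, and reinsert that entry unchanged.

Just before a level-$i$ interval starts, and just after it ends, no key has level at most $i$. So every DecreaseKey strictly lowers the priority of a key that is present. The number of operations is $O(N+NhD/\Delta)=O(N)$.

Call a key a *survivor* if it is extracted with level $j$ at the end of $v$. A key in the table of $v$ survives exactly when it is neither the string of a step in $v$ nor in the table of a proper descendant of $v$. Bob learns the set of survivors during the protocol.

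Let $K$ be the set of keys that occur as a coordinate of *every* input in $\mathcal A_\Pi$, Alice's side of the transcript's rectangle. Then $K$ is determined by $\Gamma$, and $|K|\le n$.

**Claim.** $\Pr[x\in K\mid\mathcal E]\ge1/2-o(1)$.

*Proof.* On $\mathcal E$, we have $x=y_J$, and this key does not survive. Call $y_J$ *clean* if it is in no table of a proper descendant of $v$, and is not the string of any step of $v$ other than the active slots of $C$.

The probability that a step in another child of $v$ selects the same table entry is at most $\Delta/(2hD)\le1/2$. Apart from such selections, there are $O(n_j)$ relevant strings and templates, each uniform and independent of $y_J$. Since $n_j=o(N)$, the key is clean with probability at least $1/2-o(1)$.

Suppose it is clean, and take any $X'\in\mathcal A_\Pi$. With the same $Z$, the input $(X',Y)$ defines a legal operation sequence and produces the same transcript. Bob therefore computes the same survivors. The queue never errs, so $y_J$ does not survive on this input either. Cleanliness does not depend on Alice's input, so $y_J$ must be a coordinate of $X'$. Hence $x\in K$. ∎

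The claim gives $\Pr[x\in K\mid\theta=1]\ge1/4-o(1)$. By parts (c) and (a) of Lemma 7,

$$\mathbb E[\nu_\Gamma(K)\mid\theta=0]=\Pr[x\in K\mid\theta=0]\ge1/4-o(1).$$

Since $|K|\le n$, any distribution $\nu$ on the $N$ keys has entropy at most $1+L-\nu(K)\log(N/n)$. Lemma 7(b) therefore gives

$$2\alpha\ge\big(1/4-o(1)\big)\log(N/n)-1=\Omega(\varepsilon L).$$

For small $\kappa$, this contradicts (8). ∎

## 7. Proof of Theorem 5

We use a chronogram with a random query time, in the manner of Pătraşcu and Tarniţă [10].

Let $\beta$ be the least even integer that is at least $c(2+\lambda/L)^2$, for a large constant $c$. Let $h=\lfloor\varepsilon L/(2\log\beta)\rfloor$. If $h=0$, the theorem follows from $q\ge1$. So assume $h\ge1$, which implies $\lambda/B=o(1)$.

Put $T=\beta^h\le N^{\varepsilon/2}$ and $G=\lfloor N/T\rfloor$. Then $T\le B$ and $M/G=o(1)$.

In each round $t=0,\dots,T-1$, insert the key $(g,t,r_{g,t})$ for every $g\in[G]$. The $r_{g,t}$ are independent uniform $L$-bit strings. Choose $t$ and $g$ uniformly. Just before round $t$, report all keys with first field $g$. There are at most $B$ of them, so the expected cost is $q+O(1)$.

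Let $t_0,\dots,t_{h-1}$ be the base-$\beta$ digits of $t$. Let $u_i$ be the aligned interval of $\beta^i$ rounds containing $t$. *Epoch $i$* is the union of the $t_i$ left siblings of $u_i$. The epochs are disjoint.

Let $A_i$ count the update I/Os in epoch $i$. Let $C_i$ count the update I/Os in $u_i$ to blocks last accessed in epoch $i$. Epoch $i$ lies inside $u_{i+1}$. Each I/O is counted in $C_i$ for at most one pair $(i,u_i)$. Averaging over $t$ therefore gives

$$\mathbb E A_i=O(\lambda G\beta^{i+1}/B),\qquad \sum_i\mathbb E C_i/\beta^i=O(\lambda G/B).\tag{12}$$

Fix $t$ and $i$ with $t_i\ge\beta/2$. Let $P_i(t)$ be the probability that the query accesses no block last accessed in epoch $i$.

Consider a decoder who knows the coins and all keys outside epoch $i$. Send it the internal memory at the end of the epoch, the addresses accessed in the epoch, and the contents read by the I/Os counted in $C_i$. This takes $O(w(M+A_i+BC_i))$ bits.

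The decoder can continue the simulation to round $t$ and try all $G$ queries. It abandons any query that reaches a block last accessed in epoch $i$. Each completed query reveals $t_i\beta^iL$ of the epoch's random bits. Appending the bits of the abandoned groups gives a prefix-free encoding of all the epoch's random bits. The entropy bound implies

$$P_i(t)\,Gt_i\beta^iL=O\big(w\,\mathbb E[M+A_i+BC_i\mid t]\big).$$

Each digit satisfies $t_i\ge\beta/2$ with probability $1/2$. Sum over the disjoint epochs and apply (12):

$$q+O(1)\ge h/2-O\big(hM/G+h\lambda/B+\lambda/\beta\big).$$

The first two error terms are $o(h)$. Since $h\ge\varepsilon L/(4\log\beta)$, choosing $c$ large makes the third at most $h/8$. Thus $q+O(1)\ge h/4$. As $q\ge1$, we conclude that $q=\Omega(L/\log(2+\lambda/L))$. ∎
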